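\documentclass[12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}

\title{Small Extended Formulations Cannot Decide Perfect Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\begin{abstract}
Suppose that a linear system has a variable for each edge of $K_n$, as well as any number of further variables, and that it decides the perfect matching problem: after the variables of the edges missing from a graph are fixed to zero, it is feasible exactly if the graph has a perfect matching. We prove that such a system, with nonnegative edge variables, has at least $2^{n^{1/3-o(1)}}$ inequalities, whatever its coefficients are. In particular, every smaller extended formulation for minimum cost perfect matching has an infinite integrality gap. The bound on formulations with finite gap holds also for second-order cone programs and, more generally, for all convex programs whose nonlinear constraints have bounded arity.
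\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Additional variables often make an exponentially large class of inequalities unnecessary. A clean example is the work of Faenza and Kaibel~\cite{FK09}, in which a single flow replaces all shifted-column inequalities of the packing and partitioning orbitopes. The classical class for which one would like to have such a replacement consists of Edmonds' odd cut inequalities~\cite{Edm65}
\begin{equation}\label{eq:odd}
  x(\delta(U))\ge 1\qquad\text{for all node sets $U$ of odd cardinality}
\end{equation}
for the perfect matching polytope of the complete graph $K_n=([n],E)$. Yannakakis~\cite{Yan91} ruled out small symmetric extended formulations for this polytope, and Rothvo\ss~\cite{Rot17} ruled out all small extended formulations.

These theorems concern exact optimization. They leave open whether a small linear program can at least tell if a perfect matching exists. Let us say that a polyhedron $Q\subseteq\R^E_+$ \emph{decides perfect matching} if, for every graph $G$ on $[n]$, it contains a point with support in $G$ if and only if $G$ has a perfect matching. For bipartite graphs the degree equations suffice. If $Q$ contains the perfect matching polytope, then deciding perfect matching is the same as having a \emph{finite} integrality gap for nonnegative costs, where the gap may grow with $n$ arbitrarily fast. Such a polyhedron need not satisfy~\eqref{eq:odd}. All one can say is that it satisfies
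\begin{equation}\label{eq:eps}
  x(\delta(U))\ge\varepsilon\qquad\text{for all node sets $U$ of odd cardinality}
\end{equation}
for some $\varepsilon>0$.

Let us recall what is known. Braun and Pokutta~\cite{BP15} extended the bound of Rothvo\ss{} to every fixed $\varepsilon$, that is, to every constant gap (see also~\cite{Sin18}). A recent preprint~\cite{OAI26} does the same for semidefinite formulations. The case of arbitrary $\varepsilon$ is of a different nature. It asks for the nonnegative rank of the matrix with entries $|M\cap\delta(U)|-\varepsilon$, which tends to a matrix of nonnegative rank less than $n^2$. Hence no argument that tolerates small errors in the entries can settle it. Questions of this kind were introduced by de Oliveira Oliveira and Pudl\'ak~\cite{OP19}, under the name of monotone linear programs, and by Hrube\v{s}~\cite{Hru20}. Both papers ask for superpolynomial lower bounds, and a recent discussion can be found in~\cite{Par26}. Monotone linear programs simulate monotone Boolean circuits and monotone span programs over the reals. For monotone circuits, a lower bound of $2^{n^{1/3-o(1)}}$ for perfect matching was obtained by \c{C}avalar, G\"o\"os, Riazanov, Sofronova and Sokolov~\cite{CGRSS25}. That bound holds already for bipartite graphs, so it says nothing about linear programs.

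The main contribution of this paper is that every extended formulation of a polyhedron that decides perfect matching has size
\[
  2^{\Omega((n/\log^2n)^{1/3})}
\]
(Cor.~\ref{cor:decide}). No assumption is made on symmetry or on the coefficients. The same bound holds for every relaxation with finite integrality gap, and here one may even use arbitrary convex constraints of bounded arity, such as second-order cone or exponential cone constraints (Cor.~\ref{cor:gap}). Only costs given by two-point metrics are needed. The statement about gaps holds for the minimum odd cut problem as well. A by-product is that monotone span programs for perfect matching have size $2^{\Omega(n)}$ over every field of characteristic different from two (Cor.~\ref{cor:span}).

The proof constructs, for a suitable perfect matching $M$, a linear functional that looks to the given formulation like the expectation over odd sets not crossed by $M$. Because $\varepsilon$ is arbitrary, this functional has to be exact, and it has to depend on the formulation. After fixing notation in Sect.~\ref{sec:setup}, we define in Sect.~\ref{sec:functionals} symmetric functionals $L_M$ and show that a tiny perturbation makes them vanish exactly on the crossing edges, multiplied by any prescribed space of functions (Thm.~\ref{thm:functionals}). This is the central step, and it is the one that uses that $K_n$ is not bipartite. In Sect.~\ref{sec:spread} we prove that $L_M$ is nearly constant on well spread families of matchings (Thm.~\ref{thm:spread}). In Sect.~\ref{sec:bound} a rescaling turns all absolute errors into relative ones, which yields the lower bound (Thm.~\ref{thm:main}). Sect.~\ref{sec:remarks} lists what remains open.

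Several ingredients adapt known ideas. The dimension count in Sect.~\ref{sec:functionals} is in the tradition of Smolensky~\cite{Smo87}, Razborov~\cite{Raz90}, and Pitassi and Robere~\cite{PR18}. Fixing a few coordinates in order to obtain a spread family is a standard device~\cite{GLMWZ16,KMR17,ALWZ21}. Lemma~\ref{lem:matchings} is a variant of the level-$d$ inequalities for global functions of Keevash and Lifshitz~\cite{KL23}, and the rescaling is a weak form of Forster's~\cite{For02}. We prove the versions that we need.

\section{The Setup}\label{sec:setup}

Throughout, $n$ is even and $\cM$ is the set of perfect matchings of $K_n$. The set of nodes covered by a matching $F$ is $V(F)$. We use the following functions of a node set $U$:
\begin{center}
\begin{tabular}{ll}
  $y_u$ & the indicator of $u\in U$, with $y_T=\prod_{u\in T}y_u$,\\
  $\kappa_e$ & the indicator of $e\in\delta(U)$, in which case $e$ \emph{crosses} $U$,\\
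  $\one_{W,A}$ & the indicator of $U\cap W=A$, for $A\subseteq W\subseteq[n]$.
\end{tabular}
\end{center}
Expectations, inner products and the norms $\|f\|_q$ of functions on a finite set refer to the uniform distribution. The Euclidean norm of a coefficient vector $c$ is $\|c\|$. Logarithms are to base two.

A \emph{formulation of size $r\ge1$ and arity $s$} of a set $Q\subseteq\R^E$ is a representation
\[
  Q=\{x\,:\,\text{there is $x'$ with }(x,x')\in\cA\text{ and }A_l(x,x')\in K_l\text{ for all }l\in[r]\},
\]
where $\cA$ is an affine space, the $A_l$ are affine maps to $\R^s$, and the $K_l\subseteq\R^s$ are convex. A linear extended formulation with $r$ inequalities has size $r$ and arity one. Second-order cone programs can be written with arity three, at a size linear in the total dimension of their cones. We need the following form of the factorization theorem~\cite{Yan91,GPT13}.

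\begin{lemma}\label{lem:factor}
Let $Q$ have a formulation of size $r$ and arity $s$. For finitely many points $x_i\in Q$ and affine functions $\psi_j$ that are nonnegative on $Q$, the matrix $(\psi_j(x_i))$ is a sum of $r$ nonnegative matrices of rank at most $s+1$.
\end{lemma}

\begin{proof}
Let $P$ be the set of feasible pairs $(x,x')$. Replacing each $K_l$ by $A_l(P)$ does not change $P$. A relative interior point of $P$ is then mapped into the relative interior of every $K_l$. By Fenchel duality (see \cite[Thm.~6.6 and \S31]{Roc70}), each $\psi_j$ therefore agrees on $\cA$ with a sum $\sum_l\psi_{jl}\circ A_l$, where $\psi_{jl}$ is affine and nonnegative on $K_l$. Choose $x_i'$ with $(x_i,x_i')\in P$ and take the matrices $(\psi_{jl}(A_l(x_i,x_i')))_{i,j}$.
\end{proof}

We also use some standard facts on the \emph{slice}, the family of all $t$-subsets of a $p$-set (see~\cite{Jam78,FM19}). For $j\le p/2$ let $\cH_j$ be the space of vectors $c$, indexed by the $j$-subsets, that satisfy
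\begin{equation}\label{eq:harm}
  \sum_{v\notin T}c(T\cup\{v\})=0\qquad\text{for all $(j-1)$-sets }T,
\end{equation}
and put $f_c=\sum_Tc(T)y_T$. The $\cH_j$ are pairwise non-isomorphic irreducible representations of the symmetric group, with
\[
  \dim\cH_j=\binom pj-\binom p{j-1}\ge\frac1{p+1}\binom pj .
\]
The space $\cH_j$ contains the coefficient vector of every product
\begin{equation}\label{eq:product}
  (y_{u_1}-y_{v_1})\cdots(y_{u_j}-y_{v_j})
\end{equation}
with $2j$ distinct nodes. Every function $g$ on the slice is, in a unique way, an orthogonal sum of \emph{components} $f_{c_j}$ with $c_j\in\cH_j$ and $0\le j\le\min\{t,p-t\}$. The component of degree zero is $\Ex g$.

Finally, Bonami's inequality \cite[Ch.~9]{OD14} gives $\|Y\|_q\le q^{j/2}\|Y\|_2$ for $q\ge2$ and every polynomial $Y$ of degree at most $j$ in independent uniform signs.

\section{Functionals that vanish on crossing edges}\label{sec:functionals}

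Let $n=8m+2$, and let $\cU$ be the family of all node sets of size $n/2$. These sets have odd cardinality, so each of them is crossed by every perfect matching. The next theorem provides signed measures on $\cU$ that hide this fact.

\begin{theorem}\label{thm:functionals}
There are constants $0<\alpha<1$ and $k_0$ such that the following holds for $k_0\le k\le m/100$ and $D=\lfloor\alpha k\rfloor$. There are linear functionals $L_M(f)=\sum_{U\in\cU}L(M,U)f(U)$, one for each $M\in\cM$, with these properties:
\begin{enumerate}
\item $L(\sigma M,\sigma U)=L(M,U)$ for every permutation $\sigma$ of the nodes.
\item $\sum_U|L(M,U)|\le16^k$, and $L(M,U)=0$ if $|M\cap\delta(U)|>2k+1$.
\item If $|W|\le D$, then the numbers $L_M(\one_{W,A})$, $A\subseteq W$, are nonnegative and add up to one. They vanish if an edge of $M$ joins $A$ to $W\setminus A$.
\item For every subspace $\cB\subseteq\R^{\cU}$ there are linear functionals $\Lambda_M$ on $\R^{\cU}$ with
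\begin{equation}\label{eq:exact}
  \Lambda_M(\kappa_eb)=0\qquad\text{for all }M\in\cM,\ e\in M,\ b\in\cB
\end{equation}
and, for all $f\in\R^{\cU}$,
\begin{equation}\label{eq:close}
  \Ex_{M}\,|\Lambda_M(f)-L_M(f)|\le16^k\Big(2\dim\cB\cdot(16k/m)^{D-1}\Big)^{1/2}\|f\|_\infty .
\end{equation}
\end{enumerate}
\end{theorem}

\subsection{Blocks}\label{subsec:blocks}

We split the nodes into two \emph{roots} $\rho_0,\rho_1$ and $m$ \emph{blocks}. Each block consists of four \emph{ports} and two \emph{padding pairs}. A \emph{state} is a vector $z=(z_1,\dots,z_m)\in\Omega=(\F_2^4)^m$, with one bit for each port. We call $z_i$ even or odd according to its number of ones.

A state $z$ defines a set $U(z)\in\cU$ as follows. It contains $\rho_1$, but not $\rho_0$. If $z_i$ is even, it contains the ports of block $i$ whose bits are one. If $z_i$ is odd, it contains no port of block $i$. In both cases we add the first zero, one or two padding pairs of the block, so that $U(z)$ has exactly four nodes in the block.

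Although the odd states add no new sets, they are essential. They ensure that, if three bits of a block are fixed, then the four ports can be paired so that no pair crosses $U(z)$ for either value of the fourth bit. Indeed, one value selects an even number of ports, and the other one selects none.

For $T\in\Omega$ let $\chi_T(z)=(-1)^{\langle T,z\rangle}$. A \emph{zero block} of $T$ is an index $i$ with $T_i=0$. The following lemma is the usual locally consistent solution of a Tseitin system~\cite{Gri01,Sch08}.

\begin{lemma}\label{lem:tseitin}
There is a constant $0<\alpha<1$ such that for every large $k$ the following holds with $D=\lfloor\alpha k\rfloor$. There are a perfect matching $M^*$ of the two roots and the $4k$ ports of $k$ blocks, and an integer-valued function $\varphi$ on $(\F_2^4)^k$ with $|\varphi|\le16^k$, such that for every set $I$ of at most $D$ blocks $\Ex[\varphi\mid z_I]$ is a probability density. On the support of this density, no edge of $M^*$ that has both ends among the roots and the blocks in $I$ crosses $U(z)$.
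\end{lemma}

\begin{proof}
For a constant $0<\eta\le1$ and all large $k$ there is a $4$-regular graph on $[k]$ in which at least $\eta|S|$ edges leave each set $S$ with $|S|\le k/2$ (see~\cite{Bol88}). Identify the ends of its edges with the ports. We obtain $M^*$ by replacing one edge $u_0u_1$ by $\rho_0u_0$ and $\rho_1u_1$. Let $\alpha=\eta/20$.

Consider the following equations over $\F_2$. For each block, its four bits add up to zero. For each remaining edge, the bits at its ends are equal. The bits at $u_0$ and $u_1$ are $0$ and $1$, respectively. Call a set of these equations \emph{small} if the set $S$ of blocks whose equations it contains has size less than $k/2$, and write its sum as $\langle T,z\rangle=\tau$. Every remaining edge that leaves $S$ has exactly one end in the support of $T$. So if $T$ vanishes outside a set $I$ of at most $D$ blocks, then $\eta|S|\le4\alpha k+1$, and hence $|S|<k/4$ for large $k$. Therefore the small sets for which $T$ vanishes outside $I$ form a group $G_I$ under symmetric difference.

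If $T=0$, then at most one edge leaves $S$. All cuts of a $4$-regular graph are even, so $S=\varnothing$. The other equations have disjoint supports, and thus the small set is empty. It follows that $T$ determines a member of $G_I$, and that the sums of the members of $G_I$ form a consistent system.

Let $\varphi$ be the sum of $(-1)^\tau\chi_T$ over all small sets for which $T$ has at most $D$ nonzero blocks. There are at most $16^k$ terms. The function $\Ex[\varphi\mid z_I]$ is the sum of the terms from $G_I$, so it is the density of the uniform distribution on the solutions of that consistent system. The system includes all original equations that involve only blocks in $I$. On its solutions all $z_i$, $i\in I$, are even, and the edges in question do not cross.
\end{proof}

For $e\in M^*$ the function $\kappa_e(U(z))$ depends on at most two blocks. By the lemma, its product with $\varphi$ is orthogonal to every function of at most $D-2$ blocks. In other words,
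\begin{equation}\label{eq:high}
  \varphi\cdot(\kappa_e\circ U)\in\operatorname{span}\{\chi_T\,:\,T\text{ has at least $D-1$ nonzero blocks}\}.
\end{equation}

\subsection{The construction}\label{subsec:construction}

Let $H$ be the set of all $h\in\Omega$ with exactly $k$ zero blocks. For $h\in H$ we place $M^*$ and $\varphi$ on the zero blocks of $h$, taken in increasing order, and call the results $M_h^*$ and $\varphi_h$. In every other block we call the first bit at which $h$ is one the \emph{free bit}. A \emph{box} for $h$ is a subset of $\Omega$ obtained by fixing the three remaining bits in each of these other blocks. The boxes for $h$ partition $\Omega$.

Given $h$ and a box $\beta$, we complete $M^*_h$ to a perfect matching $M(h,\beta)$. We add all padding pairs, and in each nonzero block of $h$ we pair the ports as described in Sect.~\ref{subsec:blocks}. Then
\begin{equation}\label{eq:box}
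  M(h,\beta)\cap\delta(U(z))\subseteq M_h^*\qquad\text{for all }z\in\beta .
\end{equation}

Let $\cW$ be the span of all $\chi_T$ for which $T$ has at most $k-D+1$ zero blocks. The point of the construction is that this one small space serves all $h$ and $\beta$.

\begin{lemma}\label{lem:small}
We have $\dim\cW\le2(16k/m)^{D-1}|H|$. For all $h\in H$, all boxes $\beta$ for $h$, and all $e\in M(h,\beta)$,
\[
  \chi_h\,\one_\beta\,\varphi_h\,(\kappa_e\circ U)\in\cW .
\]
\end{lemma}

\begin{proof}
The number of vectors with exactly $i$ zero blocks is $N_i=\binom mi15^{m-i}$. For $1\le i\le k$ we have $N_{i-1}/N_i=15i/(m-i+1)\le16k/m\le1/2$. Since $|H|=N_k$, the first statement follows.

If $e\notin M_h^*$, the product is zero by~\eqref{eq:box}. Let $e\in M^*_h$. Among the four factors only $\chi_h$ depends on the free bits. Hence every $\chi_T$ in the expansion of the product has $T$ equal to one at all free bits, and the zero blocks of $T$ are among the $k$ zero blocks of $h$. The factors $\chi_h$ and $\one_\beta$ do not depend on these $k$ blocks. By~\eqref{eq:high}, $T$ is nonzero on at least $D-1$ of them.
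\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:functionals}]
Choose a permutation $\sigma$ of the nodes, a vector $h\in H$ and a state $z\in\Omega$ independently and uniformly. Let $\beta$ be the box for $h$ that contains $z$. The matching $\mathbf M=\sigma M(h,\beta)$ is uniformly distributed, and it is determined by $(\sigma,h,\beta)$. Define
\[
  L_M(f)=\Ex\big[\varphi_h(z)\,f(\sigma U(z))\,\big|\,\mathbf M=M\big].
\]
Property~(1) is clear. Property~(2) follows from $|\varphi|\le16^k$, from~\eqref{eq:box}, and from $|M^*|=2k+1$. For~(3), fix $(\sigma,h,\beta)$. The set $\sigma U(z)\cap W$ depends on at most $D$ blocks. On the zero blocks among them $\varphi_h$ induces the probability distribution of Lemma~\ref{lem:tseitin}, and on the others the free bits are uniform. By that lemma and~\eqref{eq:box}, no edge of $\mathbf M$ inside $W$ crosses. Averaging over $(\sigma,h,\beta)$ gives~(3).

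For~(4), let $\Pi_\sigma$ be the orthogonal projection of $\R^\Omega$ onto the span of all products $b(\sigma U(\cdot))\,g$ with $b\in\cB$ and $g\in\cW$. Note that $\Pi_\sigma$ does not depend on $h$. Put
\[
  \psi_{\sigma,h}=\chi_h\cdot(\chi_h-\Pi_\sigma\chi_h),\qquad
  \Lambda_M(f)=\Ex\big[\psi_{\sigma,h}(z)\,\varphi_h(z)\,f(\sigma U(z))\,\big|\,\mathbf M=M\big].
\]
For fixed $(\sigma,h,\beta)$, an edge $e\in M(h,\beta)$ and $b\in\cB$, Lemma~\ref{lem:small} gives
\[
  \Ex_z\big[\one_\beta\,\psi_{\sigma,h}\,\varphi_h\,(\kappa_e\circ U)\,b(\sigma U(\cdot))\big]
  =\big\langle\chi_h-\Pi_\sigma\chi_h,\ b(\sigma U(\cdot))\cdot\chi_h\one_\beta\varphi_h(\kappa_e\circ U)\big\rangle=0 .
\]
As $\kappa_{\sigma e}(\sigma U)=\kappa_e(U)$, this proves~\eqref{eq:exact}. The $\chi_h$ are orthonormal, so
\[
  \Ex_h\|\psi_{\sigma,h}-1\|_2^2=\Ex_h\|\Pi_\sigma\chi_h\|_2^2\le\frac{\tr\Pi_\sigma}{|H|}\le\frac{\dim\cB\,\dim\cW}{|H|}.
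\]
The left-hand side of~\eqref{eq:close} is at most $16^k\|f\|_\infty\,\Ex|\psi_{\sigma,h}(z)-1|$. Thus the Cauchy--Schwarz inequality and Lemma~\ref{lem:small} yield~\eqref{eq:close}.
\end{proof}

\subsection{Span programs}\label{subsec:span}

Lemma~\ref{lem:small} has a direct consequence that is not needed later. A \emph{monotone span program} consists of a target vector and of vectors labeled by edges, whose number is its size. It accepts a graph if the target lies in the span of the vectors labeled by edges of the graph.

\begin{corollary}\label{cor:span}
Over a field of characteristic different from two, every monotone span program that accepts exactly the graphs on $[n]$ with a perfect matching has size $2^{\Omega(n)}$.
\end{corollary}

\begin{proof}
By fixing up to three edges of the matching we may assume $n=8m+2$. For $U\in\cU$ the graph $E\setminus\delta(U)$ is rejected. So some linear form is one on the target and zero on all vectors with labels outside $\delta(U)$. Let $b_i(U)$ be its value on the $i$-th vector, and let $\cB$ be the span of the functions $b_i$. Since every $M\in\cM$ is accepted, we have $1=\sum_{e\in M}\kappa_eb_{M,e}$ with $b_{M,e}\in\cB$.

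Let $k=\lfloor m/100\rfloor$. All Fourier coefficients in Lemma~\ref{lem:small} are dyadic rationals, so the lemma holds over our field. Multiply the identity for $M(h,\beta)$ by $\chi_h\one_\beta\varphi_h$ and sum over the boxes. This shows that $\chi_h\varphi_h$ lies in the span of the products $(b\circ U)g$ with $b\in\cB$ and $g\in\cW$. The functions $\chi_h\varphi_h$, $h\in H$, are linearly independent, because $\chi_h\varphi_h-\chi_h$ involves only characters with fewer than $k$ zero blocks. Hence $\dim\cB\ge|H|/\dim\cW\ge2^{D-2}$.
\end{proof}

\section{Spread families of matchings}\label{sec:spread}

From now on we fix an integer $s\ge1$ and use the functionals $L_M$ for
\begin{equation}\label{eq:param}
  k=\big\lfloor\gamma\,(n/\log^2n)^{1/3}\big\rfloor,\qquad D=\lfloor\alpha k\rfloor,\qquad d=\lfloor D/50\rfloor .
\end{equation}
Here $\gamma>0$ is a sufficiently small constant depending on $s$, and $n=8m+2$ is sufficiently large in terms of $s$ and $\gamma$.

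Let $F$ be a matching with $|F|\le d$, and let $\cM_F$ be the set of perfect matchings that contain $F$. A family $\cE\subseteq\cM_F$ is \emph{$F$-spread} if $|\cE|\ge2^{-d}|\cM_F|$ and
\[
  \Pr_{M\in\cE}[F'\subseteq M]\le2^{|F'|}\Pr_{M\in\cM_F}[F'\subseteq M]
\]
for all matchings $F'$ on $[n]\setminus V(F)$. A \emph{cell} of $F$ is a family $\cC=\{U\in\cU:U\cap V(F)=A\}$, where $A$ is a union of edges of $F$. By symmetry, the number $\theta_{\cC}=L_M(\one_{\cC})$ is the same for all $M\in\cM_F$. We write $\Ex_{\cC}$ for the average over $\cC$.

\begin{theorem}\label{thm:spread}
Let $\cE$ be $F$-spread and let $\cC$ be a cell of $F$. Then $\theta_{\cC}\ge3^{-d}$. Every function $g$ that vanishes outside $\cC$ and has $\|g\|_\infty\le n^{3d}\,\Ex_{\cC}|g|$ satisfies
\[
  \Ex_{M\in\cE}\,\big|L_M(g)-\theta_{\cC}\,\Ex_{\cC}\,g\big|\le\frac1{4s}\,\theta_{\cC}\,\Ex_{\cC}|g| .
\]
\end{theorem}

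Let $p=n-2|F|$. We identify $\cM_F$ with the perfect matchings of the $p$ nodes outside $V(F)$, and $\cC$ with the slice of their subsets of size $t=n/2-|A|$. Note that $p/3\le t\le2p/3$. Functions on $\cC$ are extended by zero. Let $J=50k$. We prepare the proof by three lemmas. The first two treat the components of degree at most $J$, and the third one treats the rest.

\begin{lemma}\label{lem:sets}
Let $g$ be a function on $\cC$ with $\|g\|_1=1$ and $\|g\|_\infty\le2^q$, where $q\ge2$. If $f_c$ is its component of degree $j$, with $1\le j\le J$, then $\|c\|\le2\cdot48^jq^{j/2}$.
\end{lemma}

\begin{proof}
All invariant inner products on $\cH_j$ are proportional. Evaluating at~\eqref{eq:product}, and using $t-j\ge p/4$ and $p-t-j\ge p/4$, we get
\begin{equation}\label{eq:norms}
  \|f_c\|_2^2=\binom{p-2j}{t-j}\binom pt^{-1}\|c\|^2\ge16^{-j}\|c\|^2 .
\end{equation}

For a partition $\pi$ of the $p$ nodes into pairs, consider the $\binom{p/2}j$ products~\eqref{eq:product} formed from pairs of $\pi$. Their coefficient vectors are orthogonal and have norm at least one. Let $P_\pi$ be the orthogonal projection of $\cH_j$ onto the span of these vectors. By Schur's lemma, the average of $P_\pi$ over all $\pi$ is the identity multiplied by $\binom{p/2}j/\dim\cH_j\ge3^{-j}$.

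The function $f_{P_\pi c}$ is a combination of those products, and the squares of its coefficients add up to at most $\|c\|^2$. Exchanging the nodes of a pair $uv$ of $\pi$ preserves the uniform distribution on $\cC$ and changes the sign of $y_u-y_v\in\{-1,0,1\}$. We perform these exchanges independently at random and apply Bonami's inequality. This gives $\|f_{P_\pi c}\|_q\le q^{j/2}\|c\|$, and hence $\|f_c\|_q\le3^jq^{j/2}\|c\|$. Since $|g|$ is a probability density,
\[
  \|f_c\|_2^2=\langle g,f_c\rangle\le\big(\Ex\,|g|\,|f_c|^q\big)^{1/q}\le2\|f_c\|_q\le2\cdot3^jq^{j/2}\|c\| .
\]
Together with~\eqref{eq:norms} this is the claim.
\end{proof}

For $c\in\cH_j$ and $M\in\cM_F$, let $Z_l$ be the sum of $c(T)$ over the $j$-sets $T$ that contain exactly $l$ edges of $M$. Summing~\eqref{eq:harm} over the $(j-1)$-sets that contain exactly $l$ edges, where $2l<j$, gives
\[
  (j-2l)Z_l+2(l+1)Z_{l+1}=0 .
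\]
Therefore all $Z_l$ vanish if $j$ is odd, while for $j=2i$
\begin{equation}\label{eq:Z}
  Z_l=(-1)^{i-l}\binom ilX_c(M),\qquad\text{where}\quad X_c(M)=Z_i .
\end{equation}

\begin{lemma}\label{lem:matchings}
If $\cE$ is $F$-spread and $c\in\cH_{2i}$ with $1\le i\le J/2$, then
\[
  \Ex_{M\in\cE}\,|X_c(M)|\le\Big(\frac{1024\,(2i+d)}p\Big)^{i/2}\|c\| .
\]
\end{lemma}

\begin{proof}
Given $M$, group its $p/2$ edges into pairs uniformly at random, leaving one over if $p/2$ is odd. Complete each pair to a $4$-cycle, choosing one of the two possibilities at random. Let $\Sigma$ be the resulting set of disjoint $4$-cycles. A \emph{selection} is a set of $i$ edges from $i$ different cycles of $\Sigma$. With sums running over all selections $R$, put
\[
  Y=2^{-i}\sum_R(-1)^{|R\setminus M|}c(V(R)),\qquad S=\Big(\sum_Rc(V(R))^2\Big)^{1/2}.
\]
We establish three estimates.

\emph{The mean of $Y$.} Fix $M$ and a $2i$-set $T$ that contains exactly $l$ edges of $M$. At most one selection $R$ has $V(R)=T$, and it satisfies $|R\setminus M|=i-l$. The probability $\pi_l$ that there is such a selection depends only on $l$. By~\eqref{eq:Z},
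\[
  \Ex[Y\mid M]=2^{-i}\sum_l(-1)^{i-l}\pi_lZ_l=2^{-i}\sum_l\binom il\pi_l\;X_c(M).
\]
The number $\pi_i$ is the probability that $i$ given edges of $M$ end up in $i$ different cycles. Revealing their partners one at a time shows $\pi_i\ge2^{-i}$. Consequently
\begin{equation}\label{eq:est1}
  |X_c(M)|\le4^i\,\Ex\big[\,|Y|\,\big|\,M\big].
\end{equation}

\emph{The size of $S$.} For $T$ as above to be covered by a selection, the $2(i-l)$ edges of $M$ that cross $T$ have to be paired among themselves. There are $(2a-1)!!\le a^a$ ways to pair $2a$ objects, so $\pi_l\le(4i/p)^{i-l}$. A given matching with $l\le i$ edges lies in a uniform member of $\cM_F$ with probability at most $(2/p)^l$. As $\cE$ is spread, $T$ contains exactly $l$ edges of a uniform $M\in\cE$ with probability at most $\binom{2i}{2l}(4i/p)^l$. Summing over $l$ and $T$ gives
\begin{equation}\label{eq:est2}
  \Ex_{M\in\cE}\,\Ex[S^2\mid M]\le(16i/p)^i\,\|c\|^2 .
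\end{equation}

\emph{The ratio.} Let first $M$ be uniform in $\cM_F$, and condition on $\Sigma$, which determines $S$. Then $M$ is given by one independent uniform sign for each cycle, and $Y$ is a homogeneous multilinear polynomial of degree $i$ in these signs. Each of its coefficients is $2^{-i}$ times a signed sum of $4^i$ values $c(V(R))$. So its $2$-norm is at most $S$. Let $q=2+d/i$, and read $0/0$ as $0$. Bonami's inequality gives $\Ex|Y/S|^q\le q^{iq/2}$. Conditioning on $M\in\cE$ costs a factor of at most $2^d$, whence
\begin{equation}\label{eq:est3}
  \Big(\Ex_{M\in\cE}\,\Ex\big[(Y/S)^2\mid M\big]\Big)^{1/2}\le2^{d/q}q^{i/2}\le2^iq^{i/2}.
\end{equation}

By \eqref{eq:est1}--\eqref{eq:est3} and the Cauchy--Schwarz inequality, the average of $|X_c|$ over $\cE$ is at most $8^i(16iq/p)^{i/2}\|c\|$.
\end{proof}

\begin{lemma}\label{lem:tail}
If a function $g$ on $\cC$ has no components of degree at most $J$, then
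\[
  \big(\Ex_{M\in\cM_F}\,L_M(g)^2\big)^{1/2}\le n^{-3k}\,\big(\Ex_{\cC}\,g^2\big)^{1/2}.
\]
\end{lemma}

\begin{proof}
For odd $i$, the sets in $\cU$ that are crossed by exactly $i$ edges of $M$ form one orbit of the stabilizer of $M$. It has at least $2^i\binom{n/2-i}{(n/2-i)/2}\ge2^{n/2}/n$ members. Parts~(1) and~(2) of Theorem~\ref{thm:functionals} thus imply $|L(M,U)|\le16^kn\,2^{-n/2}$.

Let $\Theta$ be the map that sends a function $g$ on $\cC$ to the function $M\mapsto L_M(g)$ on $\cM_F$. The kernel of $\Theta\Theta^*$ is
\[
  K(M,M')=|\cC|\sum_{U\in\cC}L(M,U)L(M',U).
\]
Let $\nu$ be the number of components of $M\cup M'$ on the $p$ nodes. A set $U\in\cC$ is determined by its crossing edges in $M$ and in $M'$ and by one bit for each component. So at most $n^{4k+2}2^\nu$ terms of the sum are nonzero, and
\[
  |K(M,M')|\le256^kn^{4k+4}2^\nu\le n^{5k}2^\nu .
\]
Reveal $M'$ edge by edge along alternating paths. When $2i$ nodes are still unmatched, the next edge closes a component with probability $1/(2i-1)$. Hence
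\[
  \Ex\,4^\nu=\prod_{i=1}^{p/2}\Big(1+\frac3{2i-1}\Big)\le\binom{p/2+3}3\le n^3,
\]
and $\tr(\Theta\Theta^*)^2=\Ex K(M,M')^2\le n^{11k}$.

The operator $\Theta^*\Theta$ commutes with the permutations of the $p$ nodes. It therefore acts on the components of degree $j$ as a scalar $\lambda_j^2$, and $\lambda_j^4\dim\cH_j\le n^{11k}$. For $j\ge J$ we have $\dim\cH_j\ge(p/J)^J/(p+1)\ge n^{25k}$. Thus $|\lambda_j|\le n^{-3k}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spread}]
Write $\theta=\theta_{\cC}$, and let $M\in\cM_F$. By symmetry, $L_M(\one_{\cC}y_u)$ is the same for all $u\notin V(F)$. Since these $y_u$ add up to $t$ on $\cC$, the common value is $\theta t/p$. By part~(3) of Theorem~\ref{thm:functionals}, the two cells obtained from $\cC$ by adding one further edge of $M$ to $F$ have the values $\theta t/p$ and $\theta(1-t/p)$. Both are at least $\theta/3$. Induction on $|F|$, starting from $L_M(1)=1$, gives $\theta\ge3^{-d}$.

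Let $1\le j\le J$ and $c\in\cH_j$. By symmetry, the value $L_M(\one_{\cC}y_T)$ for a $j$-set $T$ outside $V(F)$ depends only on the number of edges of $M$ in $T$. Hence $L_M(f_c)$ is a fixed linear combination of the $Z_l$. It is zero for odd $j$. For even $j$, equation~\eqref{eq:Z} shows
\[
  L_M(f_c)=\theta_jX_c(M)
\]
with a number $\theta_j$ that is independent of $c$ and of $M\in\cM_F$. To bound $\theta_j$, let $f_c$ be the product~\eqref{eq:product}. Let $M$ match the nodes $u_1,\dots,u_j$ among themselves, and match $v_1,\dots,v_j$ to nodes that do not occur in the product. Then $X_c(M)=1$ and $|f_c|\le1$. Part~(2) of Theorem~\ref{thm:functionals} gives $|\theta_j|\le16^k$. If $j\le D/3$, then $f_c$, extended by zero, depends on at most $2d+2j\le D$ nodes, and part~(3) gives $|\theta_j|\le\theta$.

We may assume $\Ex_{\cC}|g|=1$. Let $f_{c_j}$ be the components of $g$. The one of degree zero contributes exactly $\theta\,\Ex_{\cC}g$ to $L_M(g)$. For even $j$ with $2\le j\le J$ we combine Lemma~\ref{lem:matchings} with Lemma~\ref{lem:sets}, where $q=3d\log n\le k\log n$. We obtain
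\[
  \Ex_{M\in\cE}|X_{c_j}(M)|\le\Big(\frac{Ck^3\log^2n}n\Big)^{j/4}\le\xi^j,\qquad\xi=(C\gamma^3)^{1/4},
\]
with an absolute constant $C$. The sum of the components of degree above $J$ has $2$-norm at most $n^{3d}$ on $\cC$. By Lemma~\ref{lem:tail} and $|\cE|\ge2^{-d}|\cM_F|$, it contributes at most $2^dn^{3d-3k}\le n^{-2k}$ on average over $\cE$. Altogether, for $\xi\le1/2$,
\[
  \Ex_{M\in\cE}\,\big|L_M(g)-\theta\,\Ex_{\cC}\,g\big|\le2\xi\theta+2\cdot16^k\xi^{D/3}+n^{-2k}.
\]
Recall that $D=\lfloor\alpha k\rfloor$ and $\theta\ge3^{-d}\ge3^{-k}$. If $\gamma$ is small enough and $n$ is large, each of the three terms is at most $\theta/(12s)$.
\end{proof}

\section{The lower bound}\label{sec:bound}

We can now prove the main result, which we state for matrices.

\begin{theorem}\label{thm:main}
For every $s\ge1$ there is a constant $c_s>0$ such that the following holds for all sufficiently large even $n$. Let $\varepsilon>0$, and let $a_{M,e}$ be arbitrary real numbers for $e\in M\in\cM$. If the matrix
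\begin{equation}\label{eq:matrix}
  \Big(\sum_{e\in M\cap\delta(U)}a_{M,e}-\varepsilon\Big)_{M\in\cM,\ |U|\text{ odd}}
\end{equation}
is a sum of $r\ge1$ nonnegative matrices of rank at most $s$, then
\[
  r\ge2^{c_s(n/\log^2n)^{1/3}}.
\]
\end{theorem}

Theorem~\ref{thm:spread} applies only to functions whose maximum is not much larger than their mean. The following lemma achieves this for many functions at once.

\begin{lemma}\label{lem:scale}
Let $\cB_1,\dots,\cB_N$ be subspaces of $\R^{\cU}$ whose dimensions add up to at most $R$. Then there is a nonzero function $w\ge0$ on $\cU$ with $\|wb\|_\infty\le R\,\|wb\|_1$ for all $b\in\cB_1\cup\dots\cup\cB_N$.
\end{lemma}

\begin{proof}
Let $\Delta$ be the simplex of all $w\ge0$ with $\sum_Uw(U)=1$. For $U\in\cU$ let $\Delta_U$ be the set of $w\in\Delta$ that satisfy
\[
  w(U)^2b(U)^2\le R\,\|wb\|_2^2\qquad\text{for all }b\in\cB_1\cup\dots\cup\cB_N .
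\]
This set is closed and contains every $w\in\Delta$ with $w(U)=0$. Moreover, the sets $\Delta_U$ cover $\Delta$. To see this, choose an orthonormal basis of each space $w\cB_i$. The sum of the squares of all these functions has mean at most $R$, so it is at most $R$ at some $U$. The Cauchy--Schwarz inequality then gives $w\in\Delta_U$.

Suppose that the $\Delta_U$ have no common point. Let $\rho_U(w)$ be the distance from $w$ to $\Delta_U$, and let $\rho(w)=\max_U\rho_U(w)>0$. The vector $(\rho(w)-\rho_U(w))_U$ is nonnegative, and it is nonzero because the $\Delta_U$ cover $\Delta$. Normalizing it defines a continuous map from $\Delta$ to itself, which has a fixed point $w$ by Brouwer's theorem. For $U$ with $\rho_U(w)=\rho(w)$ we get $w(U)=0$, hence $w\in\Delta_U$. This contradicts $\rho(w)>0$.

A common point $w$ satisfies $\|wb\|_\infty^2\le R\|wb\|_2^2\le R\|wb\|_\infty\|wb\|_1$ for all $b$ in question.
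\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By fixing up to three edges of $M$ and keeping their ends out of $U$, we may assume $n=8m+2$. We keep only the columns $U\in\cU$ and use the parameters~\eqref{eq:param}. It suffices to derive a contradiction from $r\le2^{d-1}$.

Let $P_1,\dots,P_r$ be the given summands, and let $P_0$ be the constant matrix with entries $\varepsilon$. For every $M$ we have the following identity of functions on $\cU$:
\begin{equation}\label{eq:identity}
  \sum_{l=0}^rP_l(M,\cdot)=\sum_{e\in M}a_{M,e}\,\kappa_e .
\end{equation}

\emph{Step 1: The functionals.} Let $\mathcal R_l$ be the row space of $P_l$. The spaces $\one_{W,A}\mathcal R_l$, for $0\le l\le r$, $|W|\le2d$ and $A\subseteq W$, have total dimension at most $2^ds(2n+1)^{2d}\le n^{3d}$. Let $w$ be the function that Lemma~\ref{lem:scale} provides for them with $R=n^{3d}$. Let $\cB$ be the sum of the spaces $w\one_{W,A}\mathcal R_l$, and let $\Lambda_M$ be the corresponding functionals from Theorem~\ref{thm:functionals}. Since $16k/m\le n^{-1/2}$ and $d\le D/50$, inequality~\eqref{eq:close} gives
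\begin{equation}\label{eq:error}
  \Ex_M|\Lambda_M(f)-L_M(f)|\le n^{-D/6}\|f\|_\infty\le n^{-8d}\|f\|_\infty .
\end{equation}

\emph{Step 2: A spread family on which one summand has the wrong sign.} The space $\cB$ contains $w$. Multiplying~\eqref{eq:identity} by $w$ and using~\eqref{eq:exact}, we find
\[
  \sum_{l=0}^r\Lambda_M\big(wP_l(M,\cdot)\big)=0\qquad\text{for all }M\in\cM .
\]
So $\cM$ is covered by the families
\begin{align*}
  \cE_0&=\{M:\Lambda_M(wP_0(M,\cdot))\le0\},\\
  \cE_l&=\{M:\Lambda_M(wP_l(M,\cdot))<0\}\qquad(l\in[r]).
\end{align*}
If $|\cE_0|\ge|\cM|/2$, put $l=0$ and $F=\varnothing$. Otherwise choose $l\in[r]$ with $|\cE_l|\ge|\cM|/(2r)\ge2^{-d}|\cM|$, and choose a matching $F$ that maximizes
\[
  2^{-|F|}\,|\cE_l\cap\cM_F|\,/\,|\cM_F| .
\]
Comparison with the empty matching gives $|F|\le d$ and $|\cE_l\cap\cM_F|\ge2^{-d}|\cM_F|$. Comparison with $F\cup F'$ gives the second condition in the definition of spread families. In both cases, $\cE=\cE_l\cap\cM_F$ is $F$-spread. In particular, $|\cE|\ge(2n)^{-d}|\cM|$.

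\emph{Step 3: The contradiction.} For $b\in\mathcal R_l$ define
\[
  \mu(b)=\sum_{\cC}\theta_{\cC}\,\Ex_{\cC}(wb),\qquad N(b)=\sum_{\cC}\theta_{\cC}\,\Ex_{\cC}|wb|,
\]
where the sums run over the cells of $F$. Let $M\in\cE$. If $A\subseteq V(F)$ contains exactly one end of an edge $e\in F$, then $wb\one_{V(F),A}$ belongs to $\cB$ and does not change under multiplication by $\kappa_e$. By~\eqref{eq:exact} it is annihilated by $\Lambda_M$. Hence
\begin{equation}\label{eq:cells}
  \Lambda_M(wb)=\sum_{\cC}\Lambda_M(wb\one_{\cC}).
\end{equation}
By the choice of $w$, each function $g=wb\one_{\cC}$ satisfies $\|g\|_\infty\le n^{3d}\,\Ex_{\cU}|g|\le n^{3d}\,\Ex_{\cC}|g|$. Thus Theorem~\ref{thm:spread} applies to $g$. Furthermore, \eqref{eq:error} and $\theta_{\cC}\ge3^{-d}$ yield
\[
  \Ex_{M\in\cE}|\Lambda_M(g)-L_M(g)|\le(2n)^dn^{-8d}n^{3d}\,\Ex_{\cC}|g|\le\frac1{4s}\,\theta_{\cC}\,\Ex_{\cC}|g| .
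\]
Adding the two estimates and summing over the cells, we arrive at
\begin{equation}\label{eq:average}
  \Ex_{M\in\cE}\,|\Lambda_M(wb)-\mu(b)|\le\frac{N(b)}{2s}\qquad\text{for all }b\in\mathcal R_l .
\end{equation}

The function $N$ is a seminorm on $\mathcal R_l$. On its kernel $\mu$ vanishes, and by~\eqref{eq:cells} so does $b\mapsto\Lambda_M(wb)$ for every $M\in\cE$. The quotient by the kernel has dimension at most $s$. By Auerbach's lemma it has a basis of unit vectors in which every $b$ has coefficients of absolute value at most $N(b)$. Summing~\eqref{eq:average} over this basis, we find one matching $M\in\cE$ with
\[
  |\Lambda_M(wb)-\mu(b)|\le N(b)/2\qquad\text{for all }b\in\mathcal R_l .
\]
Take $b=P_l(M,\cdot)$. It is nonnegative, so $\mu(b)=N(b)$, and therefore
\[
  \Lambda_M\big(wP_l(M,\cdot)\big)\ge N(b)/2\ge0 .
\]
For $l\ge1$ this contradicts $M\in\cE_l$. For $l=0$ the only cell is $\cU$, so $N(b)=\varepsilon\,\Ex w>0$, which contradicts $M\in\cE_0$.
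\end{proof}

The results announced in the introduction follow.

\begin{corollary}\label{cor:decide}
If a polyhedron $Q\subseteq\R^E_+$ decides perfect matching, then every linear extended formulation of $Q$ has at least $2^{\Omega((n/\log^2n)^{1/3})}$ inequalities.
\end{corollary}

\begin{proof}
For each $M\in\cM$ there is a point $x^M\in Q$ with support in $M$. If $|U|$ is odd, then $E\setminus\delta(U)$ has no perfect matching, so $x(\delta(U))>0$ on $Q$. As $Q$ is a polyhedron, the infimum is attained. Hence~\eqref{eq:eps} holds on $Q$ for some $\varepsilon>0$. Apply Lemma~\ref{lem:factor} to the points $x^M$ and the functions $x(\delta(U))-\varepsilon$, and then Theorem~\ref{thm:main} with $a_{M,e}=x^M_e$ and $s=2$.
\end{proof}

This covers monotone linear programs as well. If $B\ge0$ and the system $Ax'\le b+Bx$ is feasible for exactly those $x\in\{0,1\}^E$ that contain a perfect matching, then the set of all $x\in[0,1]^E$ for which it is feasible decides perfect matching.

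\begin{corollary}\label{cor:gap}
Let $Q\subseteq\R^E$ have a formulation of size $r$ and arity $s$. Suppose that one of the following holds.
\begin{enumerate}
\item $Q$ contains the incidence vectors of all perfect matchings and has a finite integrality gap for minimum cost perfect matching with nonnegative costs.
\item $Q$ contains the incidence vectors of all odd cuts and has a finite integrality gap for the minimum odd cut problem with nonnegative costs.
\end{enumerate}
Then $r\ge2^{c_{s+1}(n/\log^2n)^{1/3}}$ for all large even $n$.
\end{corollary}

\begin{proof}
Let the gap be at most $1/\varepsilon$. In case~(1) take the incidence vector of an odd cut $\delta(U)$ as the cost vector. Every perfect matching has cost at least one, so $x(\delta(U))\ge\varepsilon$ on $Q$. In case~(2) we obtain in the same way $x(M)\ge\varepsilon$ on $Q$ for all $M\in\cM$. Lemma~\ref{lem:factor} decomposes the matrix~\eqref{eq:matrix} with all $a_{M,e}=1$, or its transpose, and Theorem~\ref{thm:main} applies.
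\end{proof}

\section{Remarks}\label{sec:remarks}

The cost vectors in case~(1) of Corollary~\ref{cor:gap} are distances between nodes placed at two locations. So the lower bound holds already for metric instances of the simplest kind. This is in contrast to the metric traveling salesman problem, whose subtour relaxation has a compact extended formulation and a constant gap.

We do not know whether the exponent $1/3$ can be raised to one, which would match the size $2^{O(n)}$ of Edmonds' description. Theorem~\ref{thm:functionals} is not the obstacle, since it works for $k$ linear in $n$. This is why Corollary~\ref{cor:span} is optimal up to the constant in the exponent. The loss occurs in Theorem~\ref{thm:spread}, which needs $k^3\log^2n$ to be small compared to $n$.

Semidefinite formulations are covered by Corollary~\ref{cor:gap} only if their blocks have bounded size. Whether a small semidefinite program with large blocks can decide perfect matching remains open. The functionals $\Lambda_M$ are available in that setting too. What is missing is a proof that, for some $M$, the functional $\Lambda_M$ is nonnegative on the squares of all members of a given space of large dimension.

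\end{document}
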